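# The one-dimensional wave equation with multiplicative fractional noise, down to the threshold $H_0+H_1=3/4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $(\partial_t^2-\partial_x^2)u=\sigma(u)\xi$, where $\xi$ is fractional noise with Hurst indices $H_0$ in time and $H_1$ in space. Quer-Sardanyons and Tindel solved this equation for $H_0,H_1>1/2$. We construct solutions whenever $H_0+H_1>3/4$, as limits of smooth approximations with one counterterm. They are global if $H_0+H_1>1$ and $\sigma\in C_b^3$, or if $H_0+H_1\le 1$ and $\sigma$ is affine. For general smooth $\sigma$ they are local in time. For systems, the threshold $3/4$ is sharp.

## 1. Introduction

Let $H_0,H_1\in(0,1)$ and $S=H_0+H_1$. Let $\xi$ be the centred Gaussian noise on $\mathbb R^2$ with
$$\mathbb E\,\xi(\phi)^2=\int|\hat\phi(\omega)|^2\mu(\omega)\,d\omega,\qquad \mu(\omega)=|\omega_0|^{1-2H_0}|\omega_1|^{1-2H_1}.$$
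The unknown $u$ takes values in $\mathbb R^d$, $d\ge1$, and $\sigma:\mathbb R^d\to\mathbb R^d$. The initial position $u_0$ is Lipschitz and the initial velocity $v_0$ is bounded. Both are deterministic.

### Previous results

- **Young theory.** Quer-Sardanyons and Tindel [1] proved global existence and uniqueness for bounded smooth $\sigma$ and $H_0,H_1>1/2$. Their parameters are $H=H_0$ and $\nu=2-2H_1$. Chen, Deya, Song and Tindel [2] developed a Young theory for the linear equation in dimensions one and two. See also [3, 4] on Stratonovich solutions.
- **Itô and Skorohod theory.** For $H_0=1/2$, Itô calculus [5] gives global solutions. It reaches $H_1>1/4$ for affine $\sigma$ (Balan, Jolis and Quer-Sardanyons [6]) and for nonlinear $\sigma$ with $\sigma(0)=0$ (Liu, Hu and Wang [7]). Song, Song and Xu [8] solve the linear Skorohod equation for $H_0\ge1/2$ and $1/4<H_1<1/2$.
- **Rough paths.** Chapouto, Li and Oh [9] prove pathwise local well-posedness for $H_0\ge1/2$, with a noise coefficient linear in $u$ and a power drift. For noise that is white in time, they reach almost space-time white noise, which is optimal for one-parameter rough paths. The theory of rough sheets [10, 11] provides integrals and change-of-variable formulas in the plane.

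To my knowledge, no solution has been constructed for general nonlinear $\sigma$ when $S\le1$ and $H_0\ne1/2$.

### New results

We use null coordinates $z=(a,b)=(t+x,t-x)$, with $dz=dt\,dx$. The dual coordinates $(\zeta_1,\zeta_2)$ satisfy $\omega_0=\zeta_1+\zeta_2$ and $\omega_1=\zeta_1-\zeta_2$. Rectangles have sides parallel to the null axes, and $w<z$ is meant coordinatewise. The wave kernel is $G(z)=\frac12 1_{z>0}$.

Let $\rho\in C_c^\infty(\mathbb R^2)$ have integral one. Put $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$ and $\xi_\varepsilon=\rho_\varepsilon*\xi$. Let $u_\varepsilon$ be the maximal mild solution, with data $(u_0,v_0)$, of
$$(\partial_t^2-\partial_x^2)u_\varepsilon=\sigma(u_\varepsilon)\xi_\varepsilon-c_\varepsilon(\sigma'\sigma)(u_\varepsilon).\tag{1}$$
Fix an even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Write $D_{X,T}=\{0\le t\le T,\ t+|x|\le X\}$.

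**Theorem 1 (main result).** *Let $3/4<S\le1$, let $\sigma$ be smooth, and set*
$$c_\varepsilon=\int G(z)\chi(a)\chi(b)\,\mathbb E[\xi_\varepsilon(z)\xi_\varepsilon(0)]\,dz .$$

*(a) For every $X>0$ there are a random time $T_*>0$ and a random field $u$ such that*
$$\|u_\varepsilon-u\|_{C^{1/4}(D_{X,T_*})}\to0\quad\text{in probability}.$$
*The norm is taken to be infinite if $u_\varepsilon$ does not exist on this set. Both $T_*$ and $u$ are functions of $\xi$, and neither depends on $\rho$. Moreover $\mathbb P(T_*<T)\le C_mT^m$ for every $m$.*

*(b) If $\sigma$ is affine, then $u_\varepsilon$ converges in probability, locally uniformly on $[0,\infty)\times\mathbb R$.*

**Theorem 2.** *Let $S>1$, $\sigma\in C_b^3$ and $c_\varepsilon=0$. Then $u_\varepsilon$ converges in probability, locally uniformly on $[0,\infty)\times\mathbb R$, to the unique Young solution (in the sense of Section 7).*

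**Theorem 3 (sharpness).** *Let $S\le3/4$, $d=2$, $\sigma(u^1,u^2)=(1,u^1)$ and $u_0=v_0=0$. For every choice of constants $c_\varepsilon$ and every point $z$ with $t>0$, we have $|u_\varepsilon(z)|\to\infty$ in probability.*

Theorem 2 uses the Young integral of [1] and contains the noises treated there. Theorem 1 needs a different method. It covers space-time white noise and noises rougher than white in both variables, such as $H_0=H_1\in(3/8,1/2)$.

Three things are not proved here:

- global existence for non-affine $\sigma$ when $S\le1$;
- the identification of the limit with the Itô solution when $H_0=1/2$;
- non-convergence for scalar equations when $S\le 3/4$.

### Method

We switch on the noise scale by scale, as a martingale. By Itô's formula, the $k$-th derivative of the solution map evolves in terms of derivatives of order at most $k+2$, with a gain $2^{-\delta j}$ at frequency $2^j$. This hierarchy is infinite. We close it with a deterministic observation (Lemma 7): if the first $n$ derivatives are bounded, each further derivative costs only a factor $2^{4j/n}$.

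Martingales in the scale come from Polchinski's equation; see [12]. Flows and inductions in the scale are used for singular equations by Duch [13] and by Deng, Nahmod and Yue [14]. The counterterm has the same form as in the parabolic case [15].

## 2. Spaces of kernels

In Sections 2–6 we assume $3/4<S\le1$. Choose $\theta<1/2$ and $\delta>0$ with
$$2\delta<\min\{\theta-(2-2S),\ 2\theta-(1-2H_0),\ 2\theta-(1-2H_1)\}.\tag{2}$$
This is the only use of $S>3/4$. Write $\theta=\frac12-4\kappa$, put $\beta=\frac14+\frac\kappa2$, and fix $p>2/\kappa$.

Let $I=[-X,X]$, and let $Q=I^2$ in null coordinates. A *slab of height* $T\le X$ is a set $Q\cap\{t_0\le t\le t_0+T\}$ with $t_0\ge0$. Implicit constants never depend on the slab, on $\varepsilon$, or on the scale index $j$.

### Mixed regularity

Let $\mathcal C_N^\alpha$ be the space of functions on $I^N$ with finite norm $\sup|\ell_1\otimes\dots\otimes\ell_N(F)|$. Here each $\ell_i$ is a point evaluation or a quotient $f\mapsto (f(y)-f(y'))/|y-y'|^\alpha$.

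Write the norm of $W^{\beta,p}(I)$ as
$$\int_I|f|^p+\iint_{I^2}\frac{|f(y)-f(y')|^p}{|y-y'|^{1+\beta p}}\,dy\,dy'=\int|\ell(f)|^p\,\nu(d\ell),$$
where $\nu$ is a measure on evaluations and differences. Let $W_N$ be the space of continuous functions on $I^N$ with finite norm
$$\|F\|^p=\int|\ell_1\otimes\dots\otimes\ell_N(F)|^p\,d\nu^{\otimes N}.$$
Tensor-valued functions are treated componentwise. We need three properties.

**(W1)** *There are continuous embeddings $\mathcal C_N^{1/4+\kappa}\subset W_N\subset\mathcal C_N^{1/4}$.*

The first follows by integration. For the second, apply the Sobolev embedding $W^{\beta,p}(I)\subset C^{1/4}(I)$ in one variable at a time.

**(W2)** *Fixing a variable, identifying two variables, and multiplying two functions are bounded operations.*

The first follows from $\sup|f|^p\lesssim\int|\ell f|^pd\nu$. So does the second, because
$$|F(y,y)-F(y',y')|\le\sup_r|F(y,r)-F(y',r)|+\sup_r|F(r,y)-F(r,y')|.$$
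The remaining variables are handled by Fubini's theorem. A product is a tensor product followed by identifications.

**(W3)** *For smooth $\phi$, the map $u\mapsto\phi(u)$ is bounded and Lipschitz on bounded subsets of $W_2$.*

If $\Delta^1,\Delta^2$ denote increments in $a$ and $b$, then
$$|\Delta^1\Delta^2\phi(u)|\lesssim|\Delta^1\Delta^2u|+\sup_b|\Delta^1u|\,\sup_a|\Delta^2u|.$$
This gives boundedness. The Lipschitz bound follows from (W2) and $\phi(u)-\phi(v)=\int_0^1\phi'(v+r(u-v))\,dr\,(u-v)$.

### Piecewise regular kernels

A *chamber* of $Q^n$ is the set specified by a strict ordering of $a_1,\dots,a_n$ and a strict ordering of $b_1,\dots,b_n$. Let $\mathcal A_n$ consist of the functions that agree on each chamber $\Gamma$ with some $F_\Gamma\in W_{2n}$, with norm
$$\|F\|^p=\sum_\Gamma\inf\|F_\Gamma\|^p.$$
Thus $\mathcal A_1=W_2$ and $G(z-w)\in\mathcal A_2$. Adding dummy variables and multiplying are bounded operations on these spaces.

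The space $\mathcal A_n$ is a quotient of a closed subspace of a separable $L^p$ space with $p\ge2$. Hence it is a separable 2-smooth Banach space.

For $e\in\{0,1\}^2$, let $\Theta_e(z)$ be the product of $1_{a>0}$ (if $e_1=1$) and $1_{b>0}$ (if $e_2=1$), with $\Theta_{(0,0)}=1$.

**Reduction to rectangles.** Fix a chamber for $\mathbf z\in Q^n$. Over it, a function $F$ in $\mathcal A_{n+1}$, respectively $\mathcal A_{n+2}$, is a sum of boundedly many terms
$$\tilde F(\mathbf z,w)1_{w<y},\qquad\text{respectively}\qquad \tilde F(\mathbf z,w,w')1_{w<y}1_{w'<y'}\Theta_e(w-w').\tag{3}$$
Here $\|\tilde F\|_W\lesssim\|F\|$, and each coordinate of $y,y'$ is either $X$ or a coordinate of $\mathbf z$.

Suppose we want to estimate in $\mathcal A_n$ an integral of (3) over $w$ and $w'$. We treat $y,y'$ as free variables, estimate the $W$ norm in all variables, and then substitute using (W2). The functionals $\ell$ acting on $\mathbf z$ commute with the integration, so by Fubini's theorem we may ignore $\mathbf z$. Increments in $y$ and $y'$ replace the two quadrants by rectangles $J,J'\subset Q$.

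By (W1), it therefore suffices to bound the integral over $J$, respectively $J\times J'$, by
$$|J|^{1/4+\kappa}\|\tilde F\|_{\mathcal C_2^{1/4}},\qquad\text{respectively}\qquad(|J||J'|)^{1/4+\kappa}\|\tilde F\|_{\mathcal C_4^{1/4}}.$$
For a random integral, the same bound in $L^p(\mathbb P)$ gives a bound in $L^p(\mathbb P;\mathcal A_n)$, again by Fubini's theorem.

A first consequence is
$$\Big\|\int_QF(\cdot,w)h(w)\,dw\Big\|_{\mathcal A_n}\lesssim\|h\|_\infty\|F\|_{\mathcal A_{n+1}}.\tag{4}$$

For $F\in\mathcal A_{n+2}$ and $(\mathbf z,w)$ in a chamber, define the *double jump*
$$[F](\mathbf z,w)=\lim_{r\downarrow0}\sum_{\iota\in\{\pm1\}^2}\iota_1\iota_2\,F(\mathbf z,w+r\iota,w).$$
For the second term in (3) it equals $e_1e_2\tilde F(\mathbf z,w,w)1_{w<y}1_{w<y'}$.

## 3. One dyadic block of the noise

Choose an even smooth $\varphi\ge0$, supported in $\{1/2\le|r|\le2\}$, with $\sum_{L\in2^{\mathbb Z}}\varphi(r/L)=1$ for $r\ne0$. For $j\ge1$, let $\varphi_j(\omega)$ be the sum of $\varphi(\omega_0/L_0)\varphi(\omega_1/L_1)$ over $\max(L_0,L_1)=2^j$. Let $\varphi_0$ be the sum over $\max(L_0,L_1)\le1$.

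For $\varepsilon\in[0,1]$ put
$$C_j(z)=\int e^{i(\omega_0t+\omega_1x)}|\hat\rho(\varepsilon\omega)|^2\varphi_j(\omega)\mu(\omega)\,d\omega,\qquad c^{(j)}=\int G\,(\chi\otimes\chi)\,C_j\,dz .$$
The function $C_j$ is even. Write $\Delta_h=\Delta^1_{h_1}\Delta^2_{h_2}$ for the rectangular increment in null coordinates.

**Lemma 4.** *Let $\Psi$ be supported in a fixed compact set, and suppose $|\Delta_h\Psi|\le|h_1h_2|^\theta$ for all $h\in\mathbb R^2$. Then*
$$\Big|\int C_j\Theta_e\Psi\,dz-2e_1e_2c^{(j)}\Psi(0)\Big|\lesssim2^{-2\delta j}.$$

*Proof.* Taking $h_1$ or $h_2$ large shows that $\Psi$ is bounded and $\theta$-Hölder. The case $j=0$ is then trivial. Let $j\ge1$ and $\lambda=2^j$.

First consider $\chi\otimes\chi$ in place of $\Psi$. For $e=(1,1)$ the left side vanishes. For $e=(0,0)$ it decays faster than any power of $\lambda$. For the other two values of $e$ it is half of the value for $e=(0,0)$, by evenness.

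Subtracting $\Psi(0)\chi\otimes\chi$, we may assume $\Psi(0)=0$. Then $\Phi=\Theta_e\Psi$ satisfies $|\Phi(z)|\lesssim|z|^\theta$.

Let $C$ be the piece of $C_j$ indexed by $(L_0,L_1)$. Rescaling and integrating by parts gives, for every $N$ and uniformly in $\varepsilon$,
$$|C(z)|\lesssim_N L_0^{2-2H_0}L_1^{2-2H_1}\langle L_0t\rangle^{-N}\langle L_1x\rangle^{-N}.\tag{5}$$
If $\min(L_0,L_1)\ge\lambda/4$, it follows that $\int|C\Phi|\lesssim\lambda^{2-2S-\theta}$.

Now let $L_0\le\lambda/8$ and $L_1=\lambda$. On the Fourier support of $C$ we have $|\zeta_1|,|\zeta_2|\in[\lambda/8,2\lambda]$. Take an even Schwartz function $\psi$ with $\hat\psi(0)=0$ and $\hat\psi=1$ on $[1/8,2]$, and put $\psi_\lambda=\lambda\psi(\lambda\cdot)$. Then
$$\int C\Phi\,dz=\iint\psi_\lambda(h_1)\psi_\lambda(h_2)\int C\,\Delta_h\Phi\,dz\,dh_1dh_2 .$$
If $\min(|a|,|b|)>|h|$, then $\Theta_e$ is constant on the four points defining $\Delta_h\Phi(z)$. Otherwise these points are within $O(|x|+|h|)$ of the origin. Hence
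$$|\Delta_h\Phi(z)|\lesssim|h|^{2\theta}\,1_{|t|\lesssim1+|h|}+(|x|+|h|)^\theta\,1_{\min(|t+x|,|t-x|)\le|h|}.$$
For fixed $x$, the last indicator confines $t$ to a set of measure at most $4|h|$. By (5),
$$\Big|\int C\Phi\Big|\lesssim\frac{L_0^{2-2H_0}}{1+L_0}\lambda^{1-2H_1-2\theta}+L_0^{2-2H_0}\lambda^{-2H_1-\theta}.$$
The sum over dyadic $L_0\le\lambda/8$ is $\lesssim j(\lambda^{1-2H_1-2\theta}+\lambda^{2-2S-\theta})$. The case $L_1\le\lambda/8$ is symmetric. Now use (2). ∎

**Lemma 5.** *Let $D,D'$ be slabs of height $T$ and let $J,J'\subset Q$ be rectangles. Let $\|F\|_{\mathcal C_4^{1/4}}\le1$, and put*
$$F^\circ(w,w')=F(w,w')1_{J\cap D}(w)1_{J'\cap D'}(w'),\qquad\Psi(v)=\int F^\circ(w+v,w)\,dw.$$
*Then $|\Delta_h\Psi|\lesssim T^{2\kappa}(|J||J'|)^{1/4+\kappa}|h_1h_2|^\theta$.*

*Proof.* Extend $F$ to $\mathbb R^4$ by projecting each coordinate onto $I$. Let $\Omega=J\cap D$ and
$$m_h=\sum_{E\subset\{1,2\}}\ \prod_{i\in E}\min(1,|h_i|^{1/4})\ \Big|\Big(\prod_{i\notin E}\Delta^i_{h_i}\Big)1_\Omega\Big|.$$
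Define $m'_h$ in the same way from $J'\cap D'$. The discrete Leibniz rule gives
$$|(\Delta_h\otimes\Delta_{-h})F^\circ(w,w')|\lesssim m_h(w)\,m'_{-h}(w').$$

Let $l_1,l_2$ be the side lengths of $J$. Since $\Omega$ is convex,
$$\|\Delta^1_{h_1}1_\Omega\|_2^2\lesssim l_2\min(l_1,|h_1|),\qquad\|\Delta^2_{h_2}1_\Omega\|_2^2\lesssim l_1\min(l_2,|h_2|).$$
The quantity $\|\Delta_h1_\Omega\|_2^2$ obeys both bounds, so it is bounded by their geometric mean. As $l_1,l_2\lesssim1$, each of the four terms of $m_h$ has squared $L^2$ norm $\lesssim(|J||h_1h_2|)^{1/2}$.

We also have $\|m_h\|_2^2\lesssim|\Omega|\lesssim|J|^{3/4}T^{1/4}$. Interpolating the two bounds with weights $2\theta$ and $1-2\theta=8\kappa$ gives
$$\|m_h\|_2\lesssim T^\kappa|J|^{1/4+\kappa}|h_1h_2|^{\theta/2}.$$

Now $\Delta_h\Delta_h\Psi(v)=\int(\Delta_h\otimes\Delta_{-h})F^\circ(w+v,w)\,dw$. The Cauchy–Schwarz inequality therefore gives the claimed bound for $\Delta_h\Delta_h\Psi$.

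To pass to $\Delta_h\Psi$, apply in each variable Marchaud's identity for bounded functions,
$$\Delta^i_r=-\sum_{m\ge0}2^{-m-1}(\Delta^i_{2^mr})^2 .$$
It follows by iterating $\Delta^i_r=\frac12\Delta^i_{2r}-\frac12(\Delta^i_r)^2$. The resulting sums converge because $\theta<1$. ∎

For $F\in\mathcal A_{n+2}$ define the *renormalised trace*
$$\mathcal T_j^{D,D'}F=\int_D\int_{D'}F(\cdot,w,w')\,C_j(w-w')\,dw'dw-2c^{(j)}\int_{D\cap D'}[F](\cdot,w)\,dw.$$

**Proposition 6.** *Let $D,D'$ be slabs of height $T$, and let $Z$ be a centred Gaussian field with covariance $C_j$. Then*
$$\|\mathcal T_j^{D,D'}F\|_{\mathcal A_n}\lesssim T^\kappa2^{-\delta j}\|F\|_{\mathcal A_{n+2}},$$
$$\Big\|\int_DF(\cdot,w)Z(w)\,dw\Big\|_{L^p(\mathbb P;\mathcal A_n)}\lesssim T^\kappa2^{-\delta j}\|F\|_{\mathcal A_{n+1}}.$$

*Proof.* Use the reduction to rectangles. In the first case, the quantity to be bounded is that of Lemma 4, with $\Psi$ from Lemma 5.

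In the second case it is the Gaussian variable $\int_{J\cap D}\tilde FZ$. Its variance is $\int C_j\Psi$, where $\Psi$ is built from $\tilde F\otimes\tilde F$. By Lemmas 4 and 5 with $e=(0,0)$, the variance is $\lesssim T^{2\kappa}2^{-2\delta j}|J|^{1/2+2\kappa}\|\tilde F\|_{\mathcal C_2^{1/4}}^2$. ∎

## 4. Derivatives of the solution map

Assume that $\sigma$ is smooth and either compactly supported or linear. Fix a slab $D$. The free wave
$$g(z)=\tfrac12\big(u_0(a)+u_0(-b)\big)+\tfrac12\int_{-b}^av_0$$
belongs to $\mathcal C^1_2$. Write $Gf(z)=\int_QG(z-w)f(w)\,dw$.

For $\eta\in C(Q)$, $c\in\mathbb R$ and a source $f\in L^\infty(Q;\mathbb R^d)$, let $U=U(\eta,c,f)\in C(Q;\mathbb R^d)$ solve
$$U=g+G\big(f+\mathcal N(U)\big),\qquad\mathcal N(v)=1_D\big(\eta\,\sigma(v)-c\,(\sigma'\sigma)(v)\big).\tag{6}$$
This is a Volterra equation with a Lipschitz nonlinearity, so it has a unique solution. By the implicit function theorem and Gronwall's lemma, $U$ is smooth in $(\eta,c,f)$ and all its derivatives are bounded on bounded sets. If $D=D_{X,T}$, then $U(\xi_\varepsilon,c_\varepsilon,0)=u_\varepsilon$ on $D$.

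Put $R_0=u=U(\eta,c,0)$. For $k\ge1$, the derivative $\partial_f^kU$ at $f=0$ has an integral kernel $R_k(z;z_1,\dots,z_k)$. Indeed, with $V=\mathcal N'(u)$, differentiating (6) gives
$$R_1=\sum_{m\ge0}G(VG)^m=G+GVG+GVR_1VG,\tag{7}$$
$$R_k=\int R_1(z;w)\sum_{|\pi|\ge2}\mathcal N^{(|\pi|)}(u)(w)\big[(R_{|B|}(w;z_B))_{B\in\pi}\big]\,dw\qquad(k\ge2).\tag{8}$$
Here $\pi$ runs over partitions of $\{1,\dots,k\}$. The series in (7) converges uniformly, by time ordering.

The kernel $GVR_1VG$ has $\mathcal C_4^1$ norm $\lesssim\|V\|_\infty^2\|R_1\|_\infty$. Together with (4) and (W3), formulas (7) and (8) show inductively that *$R_k$ belongs to $\mathcal A_{k+1}$ and depends continuously on $(\eta,c)$ in that space*. By dominated convergence, they also show that
$$R_1-G\ \text{ and }\ R_k\ (k\ge2)\ \text{ are continuous functions of their arguments.}\tag{9}$$

The next lemma closes the hierarchy.

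**Lemma 7.** *Let $n\ge1$ and $\Lambda=1+\|\eta\|_\infty+|c|$. If $\|R_m\|\le L$ for $0\le m\le n$, then*
$$\|R_k\|\le C(k,n,L)\,\Lambda^{(k-1)/n}\qquad\text{for all }k\ge1.$$

*Proof.* Let $\mathrm{Tay}$ denote the Taylor polynomial of degree $n$ in $f$ at $0$. Put
$$P=\mathrm{Tay}\,U,\qquad E=\mathrm{Tay}\,\mathcal N(P)-\mathcal N(P).$$
Apply $\mathrm{Tay}$ to (6), and use $\mathrm{Tay}\,\mathcal N(U)=\mathrm{Tay}\,\mathcal N(P)$. This gives $P=g+G(f+E+\mathcal N(P))$. By uniqueness,
$$P(f)=U\big(\eta,c,f+E(f)\big).\tag{10}$$

The derivatives of $E$ at $0$ vanish up to order $n$. For $m>n$, the chain rule shows that $\partial_f^mE(0)$ has a kernel
$$1_D(w)\big(\eta(w)F_m+cF_m'\big)(w;z_1,\dots,z_m).$$
The functions $F_m,F_m'$ involve only $R_0,\dots,R_n$, so their $\mathcal A_{m+1}$ norms are at most $C(m,n,L)$.

The claim holds for $k\le n$. For $k>n$, differentiate (10) $k$ times at $0$. The left side gives zero. By Faà di Bruno's formula, the right side is a sum over partitions $\pi$ whose blocks have size $1$ or size at least $n+1$.

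The partition into singletons contributes $R_k$. Any other partition has $r\ge1$ large blocks, so $|\pi|\le k-rn$. By (4) and induction, its contribution has norm at most
$$C\Lambda^r\|R_{|\pi|}\|\le C\Lambda^{r+(k-rn-1)/n}=C\Lambda^{(k-1)/n}.\qquad∎$$

## 5. The flow in the scale

### The evolution equation

Let $B^j$, $j\ge0$, be independent Wiener processes with values in smooth fields. The process $B^j$ is zero before time $j$, runs during $[j,j+1]$, and is constant afterwards. Its final value is the stationary field with spectral density $\varphi_j\mu$. Enlarging the probability space, we may assume $\xi=\sum_jB^j(j+1)$.

For $\varepsilon\in[0,1]$, with $\rho_0$ the Dirac mass, set
$$\eta_s=\rho_\varepsilon*\sum_jB^j(s),\qquad c(s)=\int_0^sc^{(\lfloor r\rfloor)}\,dr.$$
Let $R_k(s)=R_k^\varepsilon(s)$ and $\Lambda_s$ be the quantities of Section 4 for $(\eta_s,c(s))$. At $s=0$ we have $R_0=g$, $R_1=G$, and $R_k=0$ for $k\ge2$.

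We have $\int\langle\omega\rangle^m\varphi_j\mu\lesssim2^{j(m+4-2S)}$ for $m\ge0$. Doob's inequality in the Sobolev space $H^2(Q)\subset C(Q)$ therefore gives
$$\big\|\sup_{s\le j}\Lambda_s\big\|_{L^q}\le C_q2^{4j}\qquad(q<\infty).\tag{11}$$

By uniqueness in (6), $U(\eta+h,c,f)=U\big(\eta,c,f+1_Dh\,\sigma(U(\eta+h,c,f))\big)$. Differentiating in $h$ gives
$$\partial_\eta u[h]=\int_DA_0(z,w)h(w)\,dw,\qquad\partial_\eta^2u[h,h]=\iint_{D^2}K_0(z,w,w')h(w)h(w')\,dw\,dw',$$
where
$$A_0=R_1(z;w)\sigma(u(w)),$$
$$K_0=R_2(z;w,w')\big[\sigma(u(w)),\sigma(u(w'))\big]+2R_1(z;w)\sigma'(u(w))R_1(w;w')\sigma(u(w')).$$
Similarly, $\partial_cu=-\int_DR_1(z;w)(\sigma'\sigma)(u(w))\,dw$.

These identities hold at every $f$, so we may differentiate them $k$ times in $f$. Call the resulting kernels $A_k$ and $K_k$. Each differentiation either raises the index of a kernel by one, or acts on a function of $u$ and creates a factor $R_1$. Hence:

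> $(\ast)$ $A_k$ and $K_k$ are finite sums of products of smooth functions of $u(w)$ or $u(w')$ and of kernels $R_{m_i}$, with $m_i\ge1$ and $\sum_i m_i\le k+2$.

By (9), the only factor in $K_k$ that is discontinuous at a generic point of $\{w=w'\}$ is an undifferentiated $R_1(w;w')$. Its double jump is $1/2$. So $[K_k]$ is the kernel of the $k$-th $f$-derivative of $R_1(z;w)(\sigma'\sigma)(u(w))$. In other words,
$$\partial_cR_k=-\int_D[K_k]\,dw.$$

Itô's formula now gives, for $s\in[j,j+1]$,
$$dR_k=\int_DA_k(\cdot,w)\,d\eta_s(w)\,dw+\tfrac12\,\mathcal T_j^{D,D}K_k\,ds .\tag{12}$$
To justify (12), pair $R_k$ with a product of test functions. The result is a smooth real function of $(\eta,c)\in H^2(Q)\times\mathbb R$, to which the Hilbert space Itô formula applies. Countably many such pairings separate the points of $\mathcal A_{k+1}$.

We use the following form of the Burkholder inequality [16]. Let $B$ be a Wiener process in a Hilbert space. Let $\Phi$ be a continuous adapted process of operators into a separable 2-smooth Banach space. Then the integral $\int\Phi\,dB$ exists, and for $q\ge2$,
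$$\mathbb E\sup_s\Big\|\int_0^s\Phi\,dB\Big\|^q\le C_q\,\mathbb E\Big(\int\mathbb E'\|\Phi_rZ\|^2dr\Big)^{q/2}.\tag{13}$$
Here $Z$ is an independent copy of a unit increment of $B$, and $\mathbb E'$ averages over $Z$. The same holds for stopped integrals.

### Closing the hierarchy

Fix an integer $n\ge16/\delta$, and define
$$\tau=\tau^\varepsilon=\inf\Big\{s:\max_{0\le k\le n}\|R_k(s)-R_k(0)\|\ge3\Big\},$$
$$I_{k,j}=\sup_{j\le s\le j+1}\|R_k(s\wedge\tau)-R_k(j\wedge\tau)\|.$$

**Proposition 8.** *If $D$ has height $T$, then for all $k\ge0$ and $q<\infty$,*
$$\|I_{k,j}\|_{L^q}\le C_{k,q}\,T^\kappa2^{-\delta j},$$
*uniformly in $j$, $D$ and $\varepsilon\in[0,1]$.*

*Proof.* Put $\alpha=4/n\le\delta/4$. For $r\ge0$, let $\mathrm P(r)$ be the statement
$$\Big\|\sup_{s\le j\wedge\tau}\|R_k(s)\|\Big\|_{L^q}\le C_{k,q,r}\,2^{j(\alpha k-r)_+}\qquad\text{for all }k\ge1,\ q<\infty,\ j\ge0.$$
Lemma 7 and (11) give $\mathrm P(0)$.

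Assume $\mathrm P(r)$. Up to time $\tau$, the functions of $u$ in $(\ast)$ are bounded in $\mathcal A_1$, by (W3). Moreover,
$$\sum_i(\alpha m_i-r)_+\le(\alpha(k+2)-r)_+.$$
Insert $(\ast)$ into (12), and apply Proposition 6, (13) and Hölder's inequality. For all $k\ge0$ and $q<\infty$ we obtain
$$\|I_{k,j}\|_{L^q}\le C\,T^\kappa\,2^{-\delta j}\,2^{j(\alpha(k+2)-r)_+}.\tag{14}$$
Since $2\alpha\le\delta/2$,
$$(\alpha(k+2)-r)_+-\delta\le(\alpha k-r-\delta/4)_+-\delta/4 .$$
Summing (14) over the scales therefore proves $\mathrm P(r+\delta/4)$.

So $\mathrm P(r)$ holds for arbitrarily large $r$. Take $r\ge\alpha(k+2)$ in (14). ∎

### Proof of Theorem 1(a)

Suppose first that $\sigma$ has compact support. Take $D=D_{X,T}$. Using the flow with $\varepsilon=0$, which does not involve $\rho$, define
$$\mathcal G_D=\Big\{\sup_{s}\max_{k\le n}\|R_k^0(s)-R_k^0(0)\|\le1\Big\}.$$
If this event fails, the stopped process also moves by more than $1$. Proposition 8 then gives
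$$\mathbb P(\mathcal G_D^c)\le C_qT^{\kappa q}\qquad\text{for every }q.\tag{15}$$
On $\mathcal G_D$ we have $\tau^0=\infty$, and $R_0^0(s)$ converges in $\mathcal A_1$ as $s\to\infty$. Call the limit $u$.

We use two facts.

1. For fixed $j$ and $k$, $\sup_{s\le j}\|R_k^\varepsilon(s)-R_k^0(s)\|\to0$ almost surely as $\varepsilon\to0$. This holds because $(\eta_s,c(s))$ converges uniformly for $s\le j$, and $R_k$ is continuous in $(\eta,c)$.
2. After time $j$, the process $R_k^\varepsilon(\cdot\wedge\tau^\varepsilon)$ moves by $O(2^{-\delta j})$ in $L^q$, uniformly in $\varepsilon$. This is Proposition 8.

By fact 1, on $\mathcal G_D$ and for small $\varepsilon$, the kernels $R_k^\varepsilon$ with $k\le n$ stay within distance $2$ of their initial values up to time $j$. By fact 2,
$$\limsup_{\varepsilon\to0}\mathbb P(\mathcal G_D\cap\{\tau^\varepsilon<\infty\})\lesssim2^{-\delta j}.$$
Since $j$ is arbitrary, this limit is zero.

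For $\varepsilon>0$, the pair $(\eta_s,c(s))$ tends to $(\xi_\varepsilon,c_\varepsilon)$ as $s\to\infty$, because $\hat\rho$ is a Schwartz function. Hence $R_0^\varepsilon(s)\to u_\varepsilon$ on $D$. Now compare $u_\varepsilon$ and $u$ through $R^\varepsilon_0(j)$ and $R_0^0(j)$. Facts 1 and 2 show that $u_\varepsilon\to u$ in $C^{1/4}(D)$, in probability on $\mathcal G_D$.

On $\{\tau^\varepsilon=\infty\}$ we have $\|u_\varepsilon-g\|_\infty\le C_0$, where $C_0$ does not depend on $\sigma$. For general smooth $\sigma$, apply the above to a compactly supported function that agrees with $\sigma$ on the ball of radius $\|g\|_\infty+C_0+1$. The same conclusion follows.

It remains to remove the auxiliary randomness. Put $\mathcal G'_T=\{\mathbb P(\mathcal G_D\mid\xi)>0\}$. This event contains $\mathcal G_D$ almost surely. If events $E_m$ are determined by $\xi$ and
$$\mathbb P(E_m\cap\mathcal G_D)=\mathbb E\big[1_{E_m}\mathbb P(\mathcal G_D\mid\xi)\big]\to0,$$
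then $\mathbb P(E_m\cap\mathcal G_T')\to0$. Hence $u_\varepsilon$ is Cauchy in probability on $\mathcal G'_T$, and any two mollifiers give the same limit there.

Let $T_*$ be the largest $T\in\{X2^{-i}:i\ge0\}$ for which $\mathcal G_T'$ occurs. By (15), $T_*$ exists almost surely and has the stated tail. ∎

## 6. Affine coefficients: proof of Theorem 1(b)

After adding a component identically equal to $1$, we may assume that $\sigma(u)=Mu$ is linear. Cut $D_{X,X}$ into consecutive slabs $D_1,\dots,D_N$ of height $X/N$.

Apply Section 5 to each slab separately. Let $\tau^\varepsilon$ now denote the minimum of the $N$ stopping times, and let $\mathcal G=\bigcap_i\mathcal G_{D_i}$. By (15), $\mathbb P(\mathcal G^c)\lesssim1/N$. As before, $\mathbb P(\mathcal G\cap\{\tau^\varepsilon<\infty\})\to0$. From here on, constants may depend on $N$.

For $1\le i\le l$, let $R^{il}$ be the kernel $R_1$ for the slab $D_i\cup\dots\cup D_l$. Let $R^{0l}$ be the solution $R_0$ for $D_1\cup\dots\cup D_l$; it has no variable $z_1$.

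By (7), $R_1(w;w')$ depends only on the noise at times between those of $w'$ and $w$. Also $R_2=0$. So (12) becomes
$$\begin{aligned}dR^{il}={}&\sum_m\int_{D_m}R^{ml}(z;w)\,M\,R^{im}(w;z_1)\,d\eta_s(w)\,dw\\&+\sum_{m'\le m}\mathcal T_j^{D_m,D_{m'}}\Big(R^{ml}(z;w)\,M\,R^{m'm}(w;w')\,M\,R^{im'}(w';z_1)\Big)ds,\end{aligned}\tag{16}$$
where $m$ and $m'$ run from $\max(i,1)$ to $l$.

We claim that $\sup_{s\le\tau^\varepsilon}\|R^{il}(s)\|$ has all moments bounded uniformly in $\varepsilon$. We argue by induction on $l-i$. For $i=l\ge1$ the claim holds by the definition of $\tau^\varepsilon$.

Let $i<l$. In each product in (16), the differences of the upper indices add up to $l-i$. So $R^{il}$ occurs at most once. When it occurs, the other factors are of the form $R^{mm}$ and are bounded by a constant. All other products have bounded moments by induction.

Put $y(s)=\big\|\sup_{r\le s\wedge\tau^\varepsilon}\|R^{il}(r)\|\big\|_{L^q}$, with $q\ge2$. We first stop $R^{il}$ at a large level so that $y$ is finite. Proposition 6, (13), and the Minkowski and Cauchy–Schwarz inequalities give
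$$y(s)^2\le C+C\int_0^s2^{-\delta r}y(r)^2\,dr .$$
Gronwall's lemma bounds $y$ independently of the level, which proves the claim.

By (16) again, $R^{0N}(\cdot\wedge\tau^\varepsilon)$ moves by $O(2^{-\delta j})$ in $L^q$ after time $j$. So facts 1 and 2 hold for $R^{0N}$. Hence $u_\varepsilon$ converges uniformly on $D_{X,X}$, in probability on $\mathcal G$. Let $N\to\infty$, and then $X\to\infty$. ∎

## 7. The Young regime: proof of Theorem 2

Fix $1/2<\gamma<\gamma'<S/2$. Let $D=D_{X,X}$, $Y=G(1_D\xi)$ and $Y_\varepsilon=G(1_D\xi_\varepsilon)$. The increment of $Y$ over a rectangle $J$ is $\frac12\xi(1_{J\cap D})$.

A *Young solution* on $D$ is the restriction of a function $u\in\mathcal C_2^\gamma$ satisfying
$$u=g+\mathcal I_Y\sigma(u),\qquad\mathcal I_Yv(z)=\int_{\{w\in Q:\,w<z\}}v\,dY,$$
where the integral is the planar Young integral of [1].

**The noise.** For $J\subset Q$,
$$|\hat1_J|^2\lesssim|J|^{2\gamma'}\langle\zeta_1\rangle^{2\gamma'-2}\langle\zeta_2\rangle^{2\gamma'-2}.$$
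The right side is integrable against $\mu$. Indeed, in polar coordinates the angular singularities of $|\zeta_1\zeta_2|^{2\gamma'-2}\mu$ are distinct and integrable, and the radial integral converges at infinity because $2\gamma'<S$.

By dominated convergence, uniformly in $J$,
$$\|\xi(1_J)\|_{L^2}\lesssim|J|^{\gamma'},\qquad\|(\xi-\xi_\varepsilon)(1_J)\|_{L^2}\le o(1)|J|^{\gamma'}.$$
The set $J\cap D$ consists of at most two rectangles and one isosceles right triangle. As in [1], a triangle of side $l$ is the union over $i\ge1$ of $2^{i-1}$ squares of side $2^{-i}l$. Since $2\gamma'>1$, both bounds extend to $1_{J\cap D}$. Kolmogorov's criterion for rectangular increments now gives $Y_\varepsilon\to Y$ in $\mathcal C_2^\gamma$, in probability.

**An a priori bound.** Cut $Q$ into squares $K_{ij}$ of side $r$. Let $\|v\|_{ij}$ be the $\mathcal C_2^\gamma$ norm of $v$ on $K_{ij}$, after rescaling this square to unit size. Let $|v|_{ij}$ be the same quantity without the supremum norm.

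After rescaling, Young's estimate [1, Proposition 2.3] states that
$$\Big|\int_Jv\,dY\Big|\le C\|v\|_{ij}\,\|Y\|\,|J|^\gamma\qquad(J\subset K_{ij}),$$
where $\|Y\|=\|Y\|_{\mathcal C_2^\gamma}$. Consequently
$$\|\mathcal I_Yv\|_{ij}\le C\|Y\|r^{2\gamma}\sum_{i'\le i,\ j'\le j}\|v\|_{i'j'}.\tag{17}$$
For the seminorm $|\mathcal I_Yv|_{ij}$, only the $O(1/r)$ squares with $i'=i$ or $j'=j$ are needed.

Since $\|\sigma(v)\|_{ij}\le C(1+|v|_{ij})^2$, the quantity $A=\max_{i,j}|u_\varepsilon|_{ij}$ satisfies
$$A\le Cr+C\|Y_\varepsilon\|r^{2\gamma-1}(1+A)^2 .$$
For $r$ small in terms of an upper bound on $\|Y_\varepsilon\|$, this excludes $A=1$. Replace $\xi_\varepsilon$ by $\vartheta\xi_\varepsilon$, with $\vartheta\in[0,1]$. Then $A$ is continuous in $\vartheta$ and is less than $1$ at $\vartheta=0$. Hence $A<1$ at $\vartheta=1$.

**Stability.** Let $u,\tilde u$ be solutions driven by $Y,\tilde Y$, both with $A\le1$. As $\sigma\in C_b^3$, we have $\|\sigma(u)-\sigma(\tilde u)\|_{ij}\le C\|u-\tilde u\|_{ij}$. In the norm $\|v\|_*=\max_{i,j}2^{-i-j}\|v\|_{ij}$, (17) gives
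$$\|u-\tilde u\|_*\le C\|Y\|r^{2\gamma}\|u-\tilde u\|_*+C\|Y-\tilde Y\|.$$
For small $r$ the first term on the right can be absorbed.

So $u_\varepsilon$ is Cauchy in probability in $\mathcal C_2^\gamma$, and by (17) its limit is a Young solution. Every function in $\mathcal C_2^\gamma$ has $A\le1$ for small $r$, so the same estimate gives uniqueness. Finally, $X$ is arbitrary. ∎

## 8. Sharpness: proof of Theorem 3

Let $K$ be the triangle $\{w<z\}\cap\{t>0\}$. Since $\sigma'\sigma=(0,1)$, the second component $u_\varepsilon^2(z)$ equals a deterministic constant plus
$$\frac18\iint k(w,w')\,\xi_\varepsilon(w)\xi_\varepsilon(w')\,dw\,dw',\qquad k=1_K(w)1_K(w')\big(1_{w'<w}+1_{w<w'}\big).$$
As $k$ is symmetric, the variance of $u_\varepsilon^2(z)$ is a fixed positive multiple of
$$\iint|\hat k(\omega,\omega')|^2\,|\hat\rho(\varepsilon\omega)\hat\rho(\varepsilon\omega')|^2\mu(\omega)\mu(\omega')\,d\omega\,d\omega'.$$
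We show that this integral is infinite for $\varepsilon=0$.

Use null frequencies $\zeta=(\lambda,v_2)$ and $\zeta'=(v_1-\lambda,v_3)$, with $v\in\mathbb R^3$. Up to a constant factor, $\hat k=\int e^{-i\lambda h}\,\Gamma_v(h)\,dh$, where
$$\Gamma_v(h)=\iiint k\big((a+h,b),(a,b')\big)\,e^{-i(v_1a+v_2b+v_3b')}\,da\,db\,db'.$$
The function $\Gamma_v$ has compact support. It is Lipschitz on each side of $0$, because the translates of $1_K$ are Lipschitz in $L^1$.

Its jump at $0$, which we call $\mathcal J(v)$, is the Fourier transform of
$$1_K(a,b)\,1_K(a,b')\,\operatorname{sgn}(b-b').$$
So $\mathcal J\ne0$ on a nonempty open set. Integration by parts and the Riemann–Lebesgue lemma give $i\lambda\int e^{-i\lambda h}\Gamma_v(h)\,dh\to\mathcal J(v)$ as $\lambda\to\infty$.

For fixed $v$, we have $\mu(\omega)\mu(\omega')\sim\lambda^{4-4S}$. When $\mathcal J(v)\ne0$, the integrand is therefore asymptotic to a positive multiple of $\lambda^{2-4S}$. This is not integrable at infinity if $S\le3/4$. By Tonelli's theorem the full integral diverges, and by Fatou's lemma $\operatorname{Var}u_\varepsilon^2(z)\to\infty$.

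The Carbery–Wright inequality [17] states that a nonzero Gaussian polynomial $Z$ of degree at most two satisfies $\mathbb P(|Z|\le r\|Z\|_{L^2})\le Cr^{1/2}$, with $C$ independent of the dimension. Hence $\mathbb P(|u_\varepsilon^2(z)|\le L)\to0$ for every $L$, whatever the constants $c_\varepsilon$. ∎

This obstruction is the analogue of the divergence of the fractional Lévy area for $H\le1/4$ [18]. Deya [19] proves related ill-posedness results for wave equations.

## References

1. L. Quer-Sardanyons, S. Tindel, *The 1-d stochastic wave equation driven by a fractional Brownian motion*, arXiv preprint, April 2006; published version in Stochastic Process. Appl. 117 (2007).
2. X. Chen, A. Deya, J. Song, S. Tindel, *Hyperbolic Anderson model 2: Strichartz estimates and Stratonovich setting*, arXiv:2205.15773.
3. X. Chen, *Time-dependency in hyperbolic Anderson model: Stratonovich regime*, arXiv:2510.01412.
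4. L. Chen, *Stratonovich waves driven by space-time Gaussian noise*, arXiv:2611.23014.
5. J. B. Walsh, *An introduction to stochastic partial differential equations*, Lecture Notes in Math. 1180 (1986).
6. R. Balan, M. Jolis, L. Quer-Sardanyons, *SPDEs with fractional noise in space with index $H<1/2$*, arXiv:1407.4080.
7. S. Liu, Y. Hu, X. Wang, *Nonlinear stochastic wave equation driven by rough noise*, arXiv:2110.13800.
8. J. Song, X. Song, F. Xu, *Fractional stochastic wave equation driven by a Gaussian noise rough in space*, Bernoulli 26 (2020).
9. A. Chapouto, J. Li, T. Oh, *Fourier restriction norm method adapted to controlled paths: stochastic wave equations*, arXiv:2607.07618.
10. K. Chouk, M. Gubinelli, *Rough sheets*, arXiv:1406.7748.
11. Y. Hakiki, S. Tindel, *On Itô–Stratonovich formula for rough sheets*, arXiv:2606.20908.
12. R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surv. 21 (2024).
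13. P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.
14. Y. Deng, A. Nahmod, H. Yue, *Random tensors, propagation of randomness, and nonlinear dispersive equations*, Invent. Math. 228 (2022).
15. M. Gubinelli, P. Imkeller, N. Perkowski, *Paracontrolled distributions and singular PDEs*, arXiv:1210.2684.
16. J. van Neerven, M. Veraar, L. Weis, *Stochastic integration in Banach spaces – a survey*, Progr. Probab. 68 (2015).
17. A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).
18. L. Coutin, Z. Qian, *Stochastic analysis, rough path analysis and fractional Brownian motions*, Probab. Theory Related Fields 122 (2002).
19. A. Deya, *On ill-posedness of nonlinear stochastic wave equations driven by rough noise*, arXiv:2112.08758.
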